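\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,mathtools,amssymb}
\usepackage[colorlinks=true]{hyperref}
\allowdisplaybreaks
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sn}{S^{n-1}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\tr}{tr}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title[Anisotropic Firey problem]{Anisotropic Firey problem:\\ Uniformly elliptic norms in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for large $n$, the unit ball of a smooth norm on $\R^n$ with ellipticity ratio at most $n^{1/14}$ is determined by its cone-volume measure among all convex bodies, and that the Gauss curvature flow of such a norm contracts every smooth, strictly convex hypersurface to the Wulff shape. The same holds for every power $\alpha\geq1$ of the curvature.
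\end{abstract}

\maketitle

\section{Introduction}

For a convex body $K\subset\R^n$ containing the origin, let $h_K$ be its support function, $S_K$ its surface area measure, and
\[
d\bar V_K=\frac{h_K\,dS_K}{n\Vol(K)}
\]
its normalized cone-volume measure. We call $K$ centered if its centroid is the origin. A $C^\infty_+$ convex body with Minkowski functional $\|\cdot\|_K$ is \emph{$\gamma$-elliptic} if, for some positive definite matrix $A$,
\[
A\leq D^2\Phi\leq\gamma A\quad\text{on }\R^n\setminus\{0\},\qquad \Phi=\tfrac12\|\cdot\|_K^2.
\]
The letters $c$ and $C$ denote positive absolute constants, which may change from line to line.

\begin{theorem}\label{thm:main}
There is an absolute constant $n_0$ with the following property. Let $n\geq n_0$, $0\leq p<1$, and let $K\subset\R^n$ be a centered $\gamma$-elliptic convex body with $\gamma\leq n^{1/14}$. If a convex body $L$ contains the origin and
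\begin{equation}\label{eq:main}
h_L^{1-p}\,dS_L=h_K^{1-p}\,dS_K,
\end{equation}
then $L=K$.
\end{theorem}

No symmetry, regularity or centroid condition is imposed on $L$, and the origin may lie on its boundary.

When $K$ is a ball, this uniqueness question goes back to Firey \cite{Fir74}. It was answered for smooth solutions by Andrews \cite{And99} for $n=3$, $p=0$, and by Brendle, Choi and Daskalopoulos \cite{BCD17} in general; see \cite{IM23} for another proof. For symmetric anisotropies in the plane, see \cite{Gag93,GL94}. In higher dimensions, uniqueness without a restriction on $L$ was proved in \cite{CFL22,BS24} for data that are close to a constant in a H\"older norm. It fails for general data \cite{CLZ17,CLZ19}.

More is known when $L$ is restricted. Among origin-symmetric bodies, uniqueness was obtained under curvature pinching in \cite{Mil25,IM24}, and for unconditional $K$ by Hu and Ivaki \cite{HI26}. A proof of the symmetric log-Brunn--Minkowski inequality was then given in \cite{OAI26}. Liu, Sun and Xiong \cite{LSX26} extended it to centered bodies and settled the uniqueness question in that class. We use the following result from their preprint \cite[Thm.~1.2]{LSX26}: if $M$ and $N$ are centered convex bodies, then
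\begin{equation}\label{eq:logM}
\int_{\Sn}\log\frac{h_N}{h_M}\,d\bar V_M\geq\frac1n\log\frac{\Vol(N)}{\Vol(M)}.
\end{equation}

The limit shapes of a curvature flow are not known in advance to be centered, or even to contain the origin in their interior. Theorem~\ref{thm:main} applies to them, and gives the analogue of Firey's conjecture for the norms in question. Let $\mathcal K_K$ be the Gauss curvature of $\partial K$ as a function of the outer unit normal $\nu$.

\begin{corollary}\label{cor:flow}
Let $n$ and $K$ be as in Theorem~\ref{thm:main}, and let $\alpha\geq1$. Under the flow
\[
\partial_tX=-h_K(\nu)\left(\frac{\mathcal K}{\mathcal K_K(\nu)}\right)^{\alpha}\nu,
\]
every $C^\infty_+$ convex body shrinks to a point. Rescaled about this point to have the volume of $K$, the evolving bodies converge to $K$ in the Hausdorff metric.
\end{corollary}

The contraction to a point is due to Andrews \cite{And00}. For the ball, convergence follows from \cite{GN17,AGN16,BCD17}. For anisotropic speeds it was known when the initial body and the speed are invariant under a common group without fixed vectors; see \cite[Sec.~1]{BG23}.

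These results are not perturbative. Up to a distortion $1+o(1)$, they cover all norms at Banach--Mazur distance $o(n^{1/28})$ from the Euclidean one.

\begin{corollary}\label{cor:approx}
Let $n\geq n_0$ and $0<\varepsilon<1$. Suppose the origin-symmetric convex body $K_0$ is at Banach--Mazur distance $d\leq\frac\varepsilon2n^{1/28}$ from the ball. Then Theorem~\ref{thm:main} and Corollary~\ref{cor:flow} apply to an origin-symmetric body $K$ at distance at most $1+2\varepsilon$ from $K_0$.
\end{corollary}

\begin{proof}
We may assume that $\Phi_0=\frac12\|\cdot\|_{K_0}^2$ satisfies $|x|^2\leq2\Phi_0\leq d^2|x|^2$. With $*$ denoting the Legendre transform, put
\[
\Phi=\Big(\Phi_0^*+\frac{\varepsilon}{2d^2}|\cdot|^2\Big)^*+\frac\varepsilon2|\cdot|^2 .
\]
Then $(1+\varepsilon)^{-1}\Phi_0\leq\Phi\leq(1+\varepsilon)\Phi_0$ and $\varepsilon I\leq D^2\Phi\leq(\varepsilon+d^2/\varepsilon)I$. Averaging over rotations close to the identity makes $\Phi$ smooth away from the origin and preserves the Hessian bounds. Finally, $1+d^2/\varepsilon^2\leq n^{1/14}$.
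\end{proof}

We do not settle the problem for arbitrary norms. The constant $n_0$ produced by the proof is very large, and we do not expect the exponent $1/14$ to be optimal.

It is instructive to see where the two available methods stop. Take $p=0$. The proof in \cite{IM23} inserts the position vector of $\partial L$ into the centro-affine Poincar\'e inequality of $L$. At $L=K$ the resulting inequality is an equality only for ellipsoids. For other $K$, it can therefore give an estimate, as in \cite{HI25}, but not rigidity.

One may instead translate $L$ to a centered body $L_0$ and apply \eqref{eq:logM} in both orders. With $\rho=h_{L_0}/h_K$, this gives
\[
\int_{\Sn}\log\rho\,d\bar V_{L_0}\leq\frac1n\log\frac{\Vol(L)}{\Vol(K)}\leq\int_{\Sn}\log\rho\,d\bar V_K .
\]
The translation has changed the cone-volume measure, so the two ends no longer agree. Their difference is of second order in the oscillation of $\rho$, which is also the order of the deficits in the two inequalities.

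Our proof compares the sizes of these second-order terms. Rescale $L$ so that $\rho$ has median one, and let $v=\int(\rho-1)^2\,d\bar V_K$. Since $S_L$ and $S_K$ both have barycenter zero, the translation costs at most $Cv\log n$, provided we first thicken $L$ in case it is very thin. On the other hand, a transport argument improves the second inequality by $cn^{1/84}v$. This improvement requires that $L$ have no long spikes, and here the estimate left over from the first method is exactly what is needed. For large $n$, it follows that $v=0$.

\section{Away from the centroid}

Equation \eqref{eq:main} is preserved when the same linear map is applied to $K$ and $L$. We may thus assume that $I\leq D^2\Phi\leq\gamma I$. Support functions are extended to $\R^n$ with homogeneity one, and other functions on $\Sn$ with homogeneity zero. Put $k=h_K$ and $\mu=\bar V_K$. Then $\Phi^*=k^2/2$, and $\gamma^{-1/2}\leq k\leq1$ on $\Sn$. We assume throughout that $n$ is large and $\gamma\leq n^{1/14}$.

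Let $x$ be a random vector whose law $m$ has density proportional to $e^{-\Phi}$, and put $y=D\Phi(x)$. By polar integration, $y/|y|$ has law $\mu$ and is independent of $k(y)=\|x\|_K$, which has the $\chi_n$ distribution. Support functions and functions on the sphere are evaluated at $y$ under the expectation $\E$. In particular, $\E F=\int F\,d\mu$ for a function $F$ on $\Sn$. Since $K$ is centered, $\E x=0$. Integration by parts gives
\[
\E y=0,\qquad \E\ip{y}{\xi}^2=\E D^2\Phi[\xi,\xi]\leq\gamma|\xi|^2 .
\]
We write $G$ for a standard Gaussian vector independent of $x$.

\begin{lemma}\label{lem:basic}
Let $M$ be a convex body containing the origin, and let $R=\max_{z\in M}|z|$.
\begin{enumerate}
\item[(i)] For $q\geq1$ and $t\geq0$, we have $\E h_M(y+\sqrt t\,G)^q\leq(1+t)^{q/2}\,\E h_M^q$ and $\E h_M(G)^q\leq\E h_M^q$.
\item[(ii)] For every Lipschitz function $\chi:\R\to\R$,
\[
\Var\chi(h_M)\leq\gamma R^2\,\E\chi'(h_M)^2,\qquad
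\Var\chi(h_M/k)\leq\frac{\gamma R^2}{n-2}\,\E\chi'(h_M/k)^2 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The function $F_t(z)=\E h_M(z+\sqrt t\,G)^q$ is convex and solves $2\partial_tF_t=\Delta F_t$, where $\Delta$ is the Euclidean Laplacian. By homogeneity, $\ip{z}{DF_t}+2t\partial_tF_t=qF_t$. Hence $f(t)=\E F_t(y)$ satisfies
\[
2f'=\E\Delta F_t(y)\leq\E\tr\big(D^2\Phi(x)D^2F_t(y)\big)=\E\ip{y}{DF_t(y)}=qf-2tf'.
\]
Integration gives the first claim. The second follows on dividing by $t^{q/2}$ and letting $t\to\infty$.

(ii) The Brascamp--Lieb inequality \cite{BL76} for $m$ reads
\[
\Var F(y)\leq\E D^2\Phi(x)[DF(y),DF(y)].
\]
This proves the first inequality. For the second, write $Dh_M=(h_M/k)Dk+\zeta$ at $y$. Then $\zeta\perp y$ and $D(h_M/k)=\zeta/k$. Since $D^2\Phi(x)Dk(y)=y/k$, this decomposition is orthogonal for $D^2\Phi(x)$. Thus $D^2\Phi[\zeta,\zeta]\leq\gamma R^2$. It remains to use independence and $\E k^{-2}=1/(n-2)$.
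\end{proof}

Recall that if a real random variable $F$ satisfies $\Var\chi(F)\leq a^2\,\E\chi'(F)^2$ for all Lipschitz $\chi$, then $\|F-\E F\|_4\leq Ca$.

For a convex body $M$ with the origin in its interior, we use the functional
\[
\mathcal H(M)=\inf_{a\in\R^n}\log\int_Me^{\ip az}\,dz
\]
from \cite{LSX26}. If $M$ is centered, then $\mathcal H(M)=\log\Vol(M)$. The next lemma shows that, in the $L_2$-Minkowski inequality at $K$, the cone-volume measure can be perturbed at a cost that does not carry the factor $n$.

\begin{lemma}\label{lem:stability}
There is an absolute constant $c_0\in(0,\frac12)$ such that the following holds. Let $M$ be a convex body with the origin in its interior, and let $\psi\in C(\Sn)$ satisfy $\E\psi=0$ and $|\psi|\leq c_0/\gamma$. Then
\[
\mathcal H(M)-\log\Vol(K)\leq\frac n2\,\E\Big[(1-\psi)\Big(\frac{h_M^2}{k^2}-1\Big)\Big]+C\gamma^2\,\E\psi^2 .
\]
\end{lemma}

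\begin{proof}
Put $\Psi=\frac12\|\cdot\|_M^2$, and let $a$ minimize $\int e^{-\Psi(z)+\ip az}dz$. The probability measure $m_1$ with density proportional to $e^{-\Psi+\ip a\cdot}$ is centered. We have $e^{-\Psi}=\int_0^\infty\one_{tM}\,te^{-t^2/2}\,dt$, and likewise for $\Phi$. Therefore
\begin{equation}\label{eq:gibbs}
\mathcal H(M)-\log\Vol(K)\leq\log\frac{\int e^{-\Psi+\ip a\cdot}}{\int e^{-\Phi}}=\int(\Phi-\Psi)\,dm_1-H(m_1|m),
\end{equation}
where $H(\cdot|\cdot)$ is the relative entropy. Let
\[
B(z,z')=\Phi(z)-\Phi(z')-\ip{D\Phi(z')}{z-z'},\qquad N(t)=\sqrt{1+t^2}-1 .
\]

Let $T$ be the Brenier map from $m$ to $m_1$, and put $W=T(x)-x$. Then $\E W=0$. We first recall an estimate of Cordero-Erausquin \cite{CE17}: for an absolute constant $c_1>0$,
\begin{equation}\label{eq:transport}
H(m_1|m)\geq\E B(T(x),x)+c_1\E N(|W|).
\end{equation}
Here is a proof. Both densities are positive and locally Lipschitz, so $T$ is a $C^1$ diffeomorphism \cite{CF19}. Let $\lambda_i>0$ be the eigenvalues of the symmetric matrix $DT$. A change of variables and an integration by parts give
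\[
H(m_1|m)=\E\big[\Phi(T(x))-\Phi(x)-\log\det DT\big]=\E B(T(x),x)+\E\sum_i(\lambda_i-1-\log\lambda_i).
\]
By \cite{Caf00}, $m$ is a $1$-Lipschitz image of the Gaussian measure. The function $N$ is convex, and $t\mapsto N(\sqrt t)$ is concave and hence subadditive. The Maurey--Pisier inequality \cite[Thm.~2.2]{Pis86} thus yields
\[
\E N(|W|)\leq\E N\big(\tfrac\pi2\|DT-I\|_{\mathrm{HS}}\big)\leq C\,\E\sum_iN(\lambda_i-1).
\]
Since $N(\lambda-1)\leq C(\lambda-1-\log\lambda)$ for $\lambda>0$, we obtain \eqref{eq:transport}.

Next we couple $m$ with $(1-\psi)m$, regarding $\psi(D\Phi(x))$ as a function of $x$. Let $P_t$ be the semigroup generated by $\Delta-\ip{D\Phi}{D}$, and put $f=\int_0^\infty P_t\psi\,dt$. As $D^2\Phi\geq I$, the spectral gap is at least one, and $|DP_t\psi|\leq(e^{2t}-1)^{-1/2}\|\psi\|_\infty$; see \cite[Sec.~4.7--4.8]{BGL14}. Hence
\[
|Df|\leq\tfrac\pi2\|\psi\|_\infty,\qquad\E|Df|^2\leq\E\psi^2 .
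\]
The measures $(1-t\psi)m$, $0\leq t\leq1$, solve the continuity equation with velocity $-Df/(1-t\psi)$. By \cite[Thm.~8.2.1]{AGS08}, there is a random vector $x'$ with law $(1-\psi)m$ such that
\begin{equation}\label{eq:coupling}
|x-x'|\leq4\|\psi\|_\infty,\qquad\E|x-x'|^2\leq2\,\E\psi^2 .
\end{equation}

Put $y'=D\Phi(x')$. Young's inequality for $\Psi$ gives
\begin{align*}
(\Phi-\Psi)(T(x))&\leq B(T(x),x')+(\Psi^*-\Phi^*)(y')\\
&=B(T(x),x)+B(x,x')+\ip{W}{y-y'}+\tfrac12(h_M^2-k^2)(y').
\end{align*}
We have $B(x,x')\leq\frac\gamma2|x-x'|^2$. If $c_0\leq c_1/4$, then also $|y-y'|\leq\gamma|x-x'|\leq c_1$. Since $N^*(t)\leq t^2$ for $|t|\leq1$,
\[
\ip{W}{y-y'}\leq c_1N(|W|)+c_1^{-1}\gamma^2|x-x'|^2 .
\]
Take expectations, and use \eqref{eq:gibbs}--\eqref{eq:coupling} together with $\E k^2=n$.
\end{proof}

From now on, $L$ is a positive dilate of a solution of \eqref{eq:main}. Let $b$ be its centroid, and put
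\[
L_0=L-b,\quad h=h_L,\quad h_0=h_{L_0},\quad r=\frac hk,\quad\rho=\frac{h_0}k,\quad\ell=r-\rho=\frac{\ip b\cdot}{k}.
\]
By \eqref{eq:main}, $h>0$ holds $\mu$-almost everywhere. Moreover, a constant multiple $\sigma$ of the measure $k\,dS_L$ satisfies
\begin{equation}\label{eq:sigma}
d\sigma=r^{p-1}d\mu\quad\text{on }\{h>0\}.
\end{equation}
The measure $\sigma$ may also charge $\{h=0\}$. Surface area measures have barycenter zero, so
\begin{equation}\label{eq:closed}
\int\ell\,d\sigma=0,\qquad\E\ell=0 .
\end{equation}
With $Z=\int\rho\,d\sigma=\int r\,d\sigma=\E r^p$, we have $d\bar V_L=r^p\,d\mu/Z$ and $d\bar V_{L_0}=\rho\,d\sigma/Z$. Finally, let
\[
s=(\E h^4)^{1/4},\qquad X=Dh .
\]
The vector $X$ is defined almost everywhere, and is the unique point of $\partial L$ with the given normal.

The following lemma is the estimate that remains of the argument in \cite{IM23}. Since $L$ need not be smooth, we replace the Poincar\'e inequality by Minkowski's first inequality for a projective image of $L$.

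\begin{lemma}\label{lem:variance}
We have
\[
\frac1{\Vol(L)}\int_L|z-b|\,dz\leq Cs\sqrt{\frac\gamma n}.
\]
\end{lemma}

\begin{proof}
Let $R=\max_{z\in L}|z|$. By Lemma~\ref{lem:basic},
\[
R\leq C\,\E h(G)\leq C\,\E h,\qquad s\leq\E h+C\sqrt\gamma R\leq C\sqrt\gamma\,\E h .
\]
Since $(\E h)^2\leq\E h^p\,\E h^{2-p}\leq s^{2-p}\,\E h^p$, it follows that
\begin{equation}\label{eq:hp}
cs^p/\gamma\leq\E h^p\leq s^p .
\end{equation}
For functions on the sphere, write $\E_LF=\int F\,d\bar V_L=\E[h^pF]/\E h^p$. Under $\E_L$, the vector $X$ is distributed according to the cone measure of $\partial L$. Thus $tX$ is uniformly distributed in $L$ if $t\in[0,1]$ is independent of $X$ and has density $nt^{n-1}$.

Fix $\xi\in\R^n$ and put $\|\xi\|=\max\{h(\xi),h(-\xi)\}$. Let $\theta=\tau\xi$, where $\tau>0$ is so small that $\|\theta\|\leq\frac12$. The convex body $L'=\{z/(1-\ip\theta z):z\in L\}$ has volume
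\[
\Vol(L')=\int_L(1-\ip\theta z)^{-n-1}dz=\Vol(L)\,\E_L(1-\ip\theta X)^{-n}.
\]
Its support function $h'$ satisfies $\frac23h\leq h'\leq2h$ and $h'(y)=h(y+h'(y)\theta)$. In particular, $h'$ vanishes where $h$ does. Minkowski's first inequality therefore reads
\begin{equation}\label{eq:projective}
\big(\E_L(1-\ip\theta X)^{-n}\big)^{1/n}\leq\E_L\frac{h'}h .
\end{equation}

Let
\[
\beta(t)=h(y+t\theta)-h(y)-t\ip\theta X .
\]
By convexity, $\beta(t)/t$ is nondecreasing for $t>0$, with values in $[0,2\|\theta\|]$. The number $a=1-h/h'$ equals $\ip\theta X+\beta(h')/h'$, and $|a|\leq\|\theta\|$. Hence
\[
\frac{h'}h=\frac1{1-a}\leq1+\ip\theta X+\frac{\beta(2h)}{2h}+2\|\theta\|^2 .
\]
Expanding the left side of \eqref{eq:projective} to second order in $\tau$ and using \eqref{eq:hp}, we find
\begin{equation}\label{eq:direction}
\frac{n-1}2\Var_L\ip\xi X\leq2\|\xi\|^2+C\gamma\liminf_{\tau\to0}\frac{J_\tau(\xi)}{\tau^2},
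\qquad J_\tau(\xi)=\E\Big[\Big(\frac hs\Big)^p\,\frac{\beta(2h)}{2h}\Big].
\end{equation}

We now take $\xi=G$ and estimate the mean of $J_\tau(G)$ according to the size of $h$. By Lemma~\ref{lem:basic}(i), the mean of $\beta(t)$ is at most $t^2\tau^2s/2$ for each fixed $t$. Taking $t=2s$, we see that the set $\{h\leq s\}$ contributes at most $\tau^2s^2$.

Next let $t=2^js$, with $j\geq2$ and $t\tau\leq1$. We have
\[
0\leq4h^3\beta(t)\leq h(y+t\theta)^4-h^4-4th^3\ip\theta X .
\]
By Lemma~\ref{lem:basic}(i), the right side has mean at most $3t^2\tau^2s^4$. On $\{t/4<h\leq t/2\}$, the integrand of $J_\tau$ is at most $\beta(t)/s$. This set therefore contributes at most $48\tau^2s^3/t=48\cdot2^{-j}\tau^2s^2$.

On the remaining set, $h>\max\{s,1/(4\tau)\}$ and the integrand is at most $2\tau\|G\|h/s$. Its contribution is $O(\tau^4)$.

Since $\E\|G\|^2\leq2s^2$, Fatou's lemma and \eqref{eq:direction} give $\E_L|X-\E_LX|^2\leq C\gamma s^2/n$. Consequently,
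\[
\frac1{\Vol(L)}\int_L|z-b|\,dz\leq\frac2{\Vol(L)}\int_L|z-\E_LX|\,dz\leq Cs\sqrt{\frac\gamma n}+\frac{2R}{n+1},
\]
and $R\leq Cs$.
\end{proof}

A long spike of $L$ would carry very little volume by Lemma~\ref{lem:variance}, but it would carry many normal directions. The equation does not allow both.

\begin{lemma}\label{lem:diameter}
Let $d=\max_{z\in L}|z-b|$. Then $d\leq C\gamma^{2/3}n^{-1/6}s$.
\end{lemma}

\begin{proof}
Let $b+d\xi\in L$ with $|\xi|=1$. Since $0\in L$, the function $h$ is $2d$-Lipschitz. Put
\[
t=4\sqrt\gamma+\frac{16s}d,\qquad y_t=D\Phi(x+t\xi),\qquad a=\ip\xi{y_t-y}.
\]
The bounds on $D^2\Phi$ give $a\geq t$ and $|y_t-y|^2\leq\gamma ta\leq\gamma a^2$. We have $\E h_0=\E h\leq s$. Hence, with probability at least $\frac12$,
\[
h(y)+h_0(y)\leq8s,\qquad|\ip\xi y|\leq2\sqrt\gamma .
\]
On this event, convexity of $h_0$ gives
\[
|X(y_t)-b|\,|y_t-y|\geq h_0(y_t)-h_0(y)\geq d(a-2\sqrt\gamma)-8s\geq\frac{da}2 .
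\]
Also, $h_0(y_t)\geq da/2\geq s$ and $h(y_t)\leq8s+2\sqrt\gamma\,da\leq3\sqrt\gamma\,da$. Thus, with probability at least $\frac12$, the point $y_t$ belongs to
\[
E=\Big\{|X-b|\geq\frac d{2\sqrt\gamma},\quad h_0\geq s,\quad h\leq6\sqrt\gamma\,h_0\Big\}.
\]
The law of $x+t\xi$ has relative entropy $\E[\Phi(x+t\xi)-\Phi(x)]\leq\gamma t^2/2$ with respect to $m$. It follows that $-\frac12\log\mathbb P(y\in E)\leq\gamma t^2/2+\log2$. On $E$, we have $h_0h^{p-1}\geq s^p/(6\sqrt\gamma)$. By \eqref{eq:sigma} and \eqref{eq:hp},
\[
\bar V_{L_0}\Big\{|X-b|\geq\frac d{2\sqrt\gamma}\Big\}\geq\frac{\E[h_0h^{p-1}\one_E]}{\E h^p}\geq\frac{e^{-\gamma t^2}}{24\sqrt\gamma}.
\]

The left side is the proportion of $L$ occupied by the cone with apex $b$ over the corresponding boundary points. At least half of this cone lies at distance at least $d/(4\sqrt\gamma)$ from $b$. By Lemma~\ref{lem:variance} and Borell's lemma \cite{Bor74}, the left side is therefore at most $C\exp(-cd\sqrt n/(\gamma s))$. With $\delta=d/s$, we conclude that
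\[
\delta\sqrt n\leq C\gamma^2t^2\leq C\big(\gamma^3+\gamma^2\delta^{-2}\big).
\]
Since $\gamma^7\leq n$, the claim follows.
\end{proof}

We now fix the dilation of $L$ by requiring that $1$ be a median of $\rho$ with respect to $\mu$, and we put
\[
w=\rho-1,\qquad v=\E w^2 .
\]

\begin{lemma}\label{lem:concentration}
There is an absolute constant $C_1$ such that, with $\eta=C_1n^{-1/12}$,
\[
v\leq6\,\E\min\{w^2,\eta^2\}.
\]
\end{lemma}

\begin{proof}
Both $L$ and $L_0$ lie in the ball of radius $2d$ about the origin. By Lemma~\ref{lem:basic}(ii), $F=r$ and $F=\rho$ satisfy $\Var\chi(F)\leq\eta_0^2\,\E\chi'(F)^2$ with $\eta_0=2d\sqrt{\gamma/(n-2)}$. Since $s=\|k\|_4\|r\|_4\leq2\sqrt n\,\|r\|_4$, Lemma~\ref{lem:diameter} gives
\[
\eta_0\leq C\gamma^{7/6}n^{-1/6}\|r\|_4\leq Cn^{-1/12}\|r\|_4 .
\]
On the other hand, $\|r\|_4\leq\E r+C\eta_0=\E\rho+C\eta_0\leq1+C\eta_0$. For large $n$, we obtain $\|r\|_4\leq2$, and so $\eta_0\leq\eta$ for a suitable $C_1$.

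Each of the functions $(\pm w-\eta)_+$ vanishes on a set of measure at least $\frac12$. Its second moment is thus at most twice its variance. Hence
\[
\E(|w|-\eta)_+^2\leq2\eta^2\mu\{|w|>\eta\}\leq2\,\E\min\{w^2,\eta^2\}.
\]
It remains to use $w^2\leq2\min\{w^2,\eta^2\}+2(|w|-\eta)_+^2$.
\end{proof}

In particular, $v\leq6\eta^2$ is small. We next estimate the cost of the translation by $b$.

\begin{lemma}\label{lem:translation}
We have $\bar V_{L_0}\{\rho<\frac12\}\leq Cv$ and
\begin{equation}\label{eq:translation}
\int_{\Sn}\log\max\{\rho,n^{-3}\}\,d\bar V_{L_0}\geq\E w-Cv\log n .
\end{equation}
Moreover, if $v=0$, then $L=K$.
\end{lemma}

\begin{proof}
Let $g=r^{p-1}$, and let $\Omega\subset\Sn$ be the set where $h=0$ or $g>4$. Put $U=\int_\Omega\rho\,d\sigma$, so that $4\,\E[\rho\one_\Omega]\leq U$. By \eqref{eq:sigma} and \eqref{eq:closed},
\[
U=\E[r^p\one_\Omega]+\E[\ell g\one_{\Omega^c}]=\E[(r^p-\ell)\one_\Omega]-\E[\ell(1-g)\one_{\Omega^c}].
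\]
On $\Omega$, we have $r<1$, and hence
\[
r^p-\ell\leq1+\rho\leq3\rho+4w^2 .
\]
On $\Omega^c$, we have $(r-1)(1-g)\geq\frac14(1-g)^2$. Indeed, $0\leq1-g\leq r-1$ if $r\geq1$, and $1-r\geq1-1/g\geq(g-1)/4\geq0$ if $r<1$. Since $\ell=r-1-w$, it follows that
\[
\ell(1-g)\geq\tfrac18(1-g)^2-2w^2\quad\text{on }\Omega^c .
\]
Combining these estimates gives
\begin{equation}\label{eq:balance}
\tfrac14U+\tfrac18\E[(1-g)^2\one_{\Omega^c}]\leq4v .
\end{equation}

Consequently, $\mu(\Omega)\leq\E[(2\rho+4w^2)\one_\Omega]\leq12v$. If $v=0$, then $g=1$ almost everywhere, so $r\equiv1$ and $L=K$. In general, $\rho g-1=wg+(g-1)$, and \eqref{eq:balance} shows that
\[
|Z-1|=\big|U+\E[\rho g\one_{\Omega^c}]-1\big|\leq C\sqrt v\leq\tfrac12 .
\]
The first claim follows from $Z\,\bar V_{L_0}\{\rho<\frac12\}\leq U+2\mu\{\rho<\frac12\}\leq24v$.

Using $\rho\log\rho\geq w$ on $\Omega^c$, we obtain
\begin{align*}
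\int\rho\log\max\{\rho,n^{-3}\}\,d\sigma
&\geq\E[wg\one_{\Omega^c}]-3U\log n\\
&=\E w-\E[w\one_\Omega]-\E[w(1-g)\one_{\Omega^c}]-3U\log n\\
&\geq\E w-Cv\log n .
\end{align*}
In the last step we used $\E[w\one_\Omega]\leq U/4$, the Cauchy--Schwarz inequality and \eqref{eq:balance}. Since $|\E w|\leq\sqrt v$, division by $Z$ gives \eqref{eq:translation}.
\end{proof}

The truncation in \eqref{eq:translation} is needed because we have no lower bound on the width of $L$. To accommodate it, we combine \eqref{eq:logM} with a fibering argument of the kind used by Milman and Pajor \cite{MP00}.

\begin{lemma}\label{lem:thickening}
There is a convex body $M$, with the origin in its interior, such that $h_M/k\leq\rho+v$ and
\begin{equation}\label{eq:thickening}
\mathcal H(M)-\log\Vol(K)\geq n\int_{\Sn}\log\max\{\rho,n^{-3}\}\,d\bar V_{L_0}.
\end{equation}
\end{lemma}

\begin{proof}
Put $\varepsilon=n^{-3}$, and let $a=h_0(e)$ be the minimum of $h_0$ on $\Sn$. If $a\geq\varepsilon$, then $\rho\geq\varepsilon$. In this case, $M=L_0$ satisfies \eqref{eq:thickening} by \eqref{eq:logM}.

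Suppose that $a<\varepsilon$. Since $-L_0\subset nL_0$, the width of $L$ in the direction $e$ is at most $(n+1)a$. By Cauchy's projection formula,
\[
\int\frac a{h_0}\,d\bar V_{L_0}\geq\frac a{n\Vol(L)}\int|\ip ue|\,dS_L(u)\geq\frac2{n(n+1)}.
\]
The function $a/h_0$ is at most $1$, and it is at most $2\sqrt\gamma\,\varepsilon$ where $\rho\geq\frac12$. Lemma~\ref{lem:translation} thus gives $n^{-2}\leq2\sqrt\gamma\,\varepsilon+Cv$. For large $n$, it follows that $v\geq\sqrt\gamma\,\varepsilon$. Therefore $M=L_0+(-\varepsilon K)$ satisfies $h_M/k\leq\rho+v$.

Let $Y_1$ and $Y_2$ be independent and uniformly distributed in $L_0$ and $\varepsilon K$, respectively. Then $Y=Y_1-Y_2$ takes values in $M$ and has mean zero. By Jensen's inequality, its differential entropy is at most $\mathcal H(M)$. Given $Y$, the vector $Y_1$ is uniformly distributed in
\[
Q=L_0\cap(Y+\varepsilon K).
\]
The chain rule for entropy gives
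\begin{equation}\label{eq:chain}
\mathcal H(M)\geq\log\Vol(L_0)+\log\Vol(\varepsilon K)-\E_Y\log\Vol(Q).
\end{equation}
The centroid $b_Q$ of $Q$ has mean zero, as does $Y$. Hence $\E_Yh_{Q-b_Q}\leq\min\{h_0,\varepsilon k\}$. Applying \eqref{eq:logM} to $L_0$ and $Q-b_Q$, and then Jensen's inequality, we find
\[
\E_Y\log\frac{\Vol(Q)}{\Vol(L_0)}\leq n\int\log\min\Big\{1,\frac\varepsilon\rho\Big\}\,d\bar V_{L_0}.
\]
Together with \eqref{eq:chain}, this is \eqref{eq:thickening}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\eta$ be as in Lemma~\ref{lem:concentration}, and define
\[
\tilde w=\max\{-\eta,\min\{w,\eta\}\},\qquad\lambda=\frac{c_0}{2\gamma\eta},\qquad\psi=\lambda(\tilde w-\E\tilde w).
\]
Then $\E\psi=0$, $|\psi|\leq c_0/\gamma$ and $\E\psi^2\leq\lambda^2v$. Both $\tilde w$ and $w-\tilde w$ are nondecreasing functions of $w$, and $0$ is a median of $\tilde w$. Therefore, by Lemma~\ref{lem:concentration},
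\[
\E[\psi w]=\lambda\Cov(\tilde w,w)\geq\lambda\Var\tilde w\geq\frac\lambda2\,\E\tilde w^2\geq\frac{\lambda v}{12}.
\]

Let $M$ be the body from Lemma~\ref{lem:thickening}. It satisfies
\[
\frac12\Big(\frac{h_M^2}{k^2}-1\Big)\leq w+\frac{w^2}2+v\rho+\frac{v^2}2 .
\]
Since $0\leq1-\psi\leq2$, Lemmas~\ref{lem:translation}, \ref{lem:thickening} and~\ref{lem:stability} yield
\[
\E w-Cv\log n\leq\frac{\mathcal H(M)-\log\Vol(K)}n\leq\E w-\frac{\lambda v}{12}+Cv+\frac{C\gamma^2\lambda^2}n\,v .
\]
Here $\gamma^2\lambda^2\leq Cn^{1/6}$, so $\lambda v\leq Cv\log n$. On the other hand,
\[
\lambda\geq cn^{1/12-1/14}=cn^{1/84}.
\]
If $n_0$ is large enough, then $v=0$. By Lemma~\ref{lem:translation}, the original solution is a dilate of $K$. The left side of \eqref{eq:main} is homogeneous of degree $n-p\neq0$ in $L$, so the dilation factor is one.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:flow}]
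Put $p=1-1/\alpha$, and let $\omega$ be the probability measure proportional to $h_K^{1-p}dS_K$. By \cite[Thm.~13]{And00}, the flow contracts to a point, which we take to be the origin. Let $L_t$, $t\geq0$, be the rescaled bodies, with time chosen so that the unrescaled bodies are a fixed multiple of $e^{-t}L_t$. For $z\in L$, define
\[
\mathcal E(L,z)=\frac1p\log\int h_{L-z}^p\,d\omega,
\]
read as $\int\log h_{L-z}\,d\omega$ when $p=0$. Let $\zeta_t$ be the density, with respect to $\bar V_{L_t}$, of the probability measure proportional to $h_{L_t}^p\,d\omega$.

By \cite[Thm.~2.1, Lem.~3.2]{BG23}, the bodies $L_t$ are uniformly bounded, $\sup_z\mathcal E(L_t,z)$ decreases to a finite limit $\mathcal E_\infty$, and
\begin{equation}\label{eq:entropy}
\mathcal E(L_t,0)\geq\mathcal E_\infty+\int_t^\infty I(t')\,dt',\qquad I(t)=\frac{\int\zeta_t^{1+\alpha}\,d\bar V_{L_t}}{\int\zeta_t^\alpha\,d\bar V_{L_t}}-1 .
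\end{equation}
Since $\alpha\geq1$, the log-convexity of moments gives $I(t)\geq\int(\zeta_t-1)^2\,d\bar V_{L_t}$.

Suppose that $t_j\to\infty$ and $L_{t_j}\to L$. As $I$ is integrable, there are $t_j'\geq t_j$ with $t_j'-t_j\to0$ and $I(t_j')\to0$. We have $L_{t_j'}\subset e^{t_j'-t_j}L_{t_j}$, and all the bodies $L_t$ have the same volume. Hence $L_{t_j'}\to L$ as well. By the weak continuity of cone-volume measures,
\[
h_L\,dS_L=\kappa h_L^p\,d\omega\quad\text{for some }\kappa>0,
\]
where $h_L^0=1$.

If $p>0$, then \eqref{eq:entropy} also shows that the origin maximizes $\mathcal E(L,\cdot)$. This forces $\omega\{h_L=0\}=0$. Indeed, if $b$ is the centroid of $L$, then $h_{L-\varepsilon b}=(1-\varepsilon)h_L+\varepsilon h_{L-b}$. Thus $\int h_{L-\varepsilon b}^p\,d\omega$ would otherwise gain a term of order $\varepsilon^p$ on $\{h_L=0\}$, while losing only $O(\varepsilon)$ elsewhere.

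In either case, $h_L^{1-p}dS_L=\kappa\,d\omega$. By Theorem~\ref{thm:main}, $L$ is a dilate of $K$. Since the volumes agree, $L=K$. Every limit point of $L_t$ is therefore $K$.
\end{proof}

\end{document}
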